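# Planar Eulerian orientations and four-coloured triangulations have local limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the six-vertex model on random planar maps has a local limit for every weight $\omega\ge0$. We prove the same for uniform planar Eulerian orientations and for uniform four-coloured triangulations.

**AMS classification:** 60C05, 05C30, 05A16, 82B20.

## 1. Introduction

The enumeration of planar maps carrying an additional structure has a long history, which includes Tutte's work on coloured triangulations [Tu2]. In physics, such maps model two-dimensional quantum gravity coupled to matter. A basic example of a structure is an *Eulerian orientation*, in which every vertex has equal in-degree and out-degree. On 4-regular maps, with a weight $\omega$ at each vertex where the orientations alternate, this is the six-vertex model studied by Kostov [Ko1] and Zinn-Justin [ZJ]. For $0\le\omega\le2$ it is expected to have central charge $1$. Bousquet-Mélou and Elvey Price [BE1] counted Eulerian orientations of general and of 4-regular planar maps, and found asymptotics of order $\mu^n/(n\log n)^2$. The generating series for arbitrary $\omega$ is computed in [EZ, BE2], and bijections are given in [Bu, ADS].

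One may also ask what a large random map looks like near a typical edge. For uniform triangulations and quadrangulations, the answer is the local limit constructed by Angel and Schramm [AS] and by Krikun [Kr]. In the presence of matter, local limits are known for example for the critical Fortuin–Kasteleyn model, through an encoding by random words [Sh, Ch]. They are also known for the Ising model, whose generating series are algebraic, by work of Albenque, Ménard and Schaeffer [AMS].

To our knowledge, the existence of a local limit was open for Eulerian orientations, for the six-vertex model and for four-coloured triangulations. The difficulty is that a neighbourhood of the root may carry any boundary condition, while the available formulas concern special ones.

Theorem 1 below establishes these local limits. It covers every $\omega\ge0$, and in particular uniform three-coloured quadrangulations. The overall plan is that of [AS, AMS]. The main new step is to show that the partition function with an arbitrary boundary condition is a polynomial in explicit contour integrals, whose singularities can be analysed. Section 2 defines the models, and Section 3 computes the partition functions. The theorem is stated and proved in Section 4.

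## 2. Preliminaries

### 2.1. Maps and local convergence

Maps are planar and rooted at a *dart* (an oriented edge), or equivalently at a corner. A *decoration* gives each dart a type in a finite set. The *local topology* is the usual one: maps converge if, for each $r$, their decorated balls of radius $r$ for the graph distance eventually coincide.

We also use a weaker topology. A *move* reverses a dart, or turns it one step around its origin. The *dart ball* of radius $r$ consists of the darts within $r$ moves of the root, together with their types and the moves between them. It has at most $4^r$ elements. Dart balls define the *dart topology*. This topology is invariant under duality and has a compact completion, in which vertices may have infinite degree.

We say that a finite random map has a *uniform root* if the law of the undecorated map is invariant under re-rooting at a uniform dart.

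**Lemma 1.** *Consider random decorated maps with a uniform root that converge in law for the dart topology. If the degree of the root vertex is tight, they converge in law for the local topology.*

*Proof.* A fixed sequence of moves permutes the darts. So the degree of the vertex it leads to has the same law as the root degree. All degrees in the limit are therefore a.s. finite, and each ball of the limit is determined by a finite dart ball. ∎

### 2.2. Labelled quadrangulations and coloured triangulations

A *labelled map* has integer labels on its vertices, defined up to translation, that differ by $\pm1$ along each edge. The type of a dart is *up* or *down*. Labelled maps are the duals of Eulerian orientations.

In a labelled quadrangulation, a face is either *alternating*, with labels $(\ell,\ell+1,\ell,\ell+1)$, or *colourful*, with labels $(\ell,\ell+1,\ell+2,\ell+1)$. Fix $\omega\ge0$. Let $\mathbf Q_n$ be a labelled quadrangulation with $n$ faces, rooted at a dart from $0$ to $1$, chosen with probability proportional to $\omega^{\#\text{alternating faces}}$. Its dual is the six-vertex model. For $\omega=1$, reducing the labels modulo $3$ gives a uniform properly three-coloured quadrangulation [BE1].

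Now colour the vertices of a triangulation properly with the four elements of $(\mathbb Z/2)^2$. Multiple edges are allowed. Give each edge the difference of the colours of its ends, denoted $\mathsf a$, $\mathsf b$ or $\mathsf c$. Up to translation of the vertex colours, this is the same as an edge colouring in which every triangle sees all three letters. Let $\mathbf T_n$ be uniform among such triangulations with $2n$ faces and root edge $\mathsf a$.

In both models there are $n+2$ vertices, and $Z_n$ denotes the total weight. Reversing the labels, or permuting the letters, shows that the root is uniform.

### 2.3. The Ambjørn–Budd bijection

Let $\mathbf O_n$ be uniform among rooted planar maps with $n$ edges equipped with an Eulerian orientation. We recall its relation to the case $\omega=0$ ([AB, Theorem 1]; see also [BE2, §2.2]).

Let $Q$ have only colourful faces. In each face $(\ell,\ell+1,\ell+2,\ell+1)$, draw a new edge along one of the two sides $\{\ell+1,\ell+2\}$, the choice being fixed by the orientation of the sphere. Then erase the old edges and the local minima. This defines a bijection $\Phi$ from colourful quadrangulations with $n$ faces to rooted labelled maps with $n$ edges. Thus, for $\omega=0$, the dual of $\Phi(\mathbf Q_n)$ has the law of $\mathbf O_n$.

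The inverse adds a vertex in each face, with label one less than the minimum of that face. It then joins each corner to its *successor*, which is the next corner of the face with a smaller label, or the new vertex if there is none. Edges of $Q$ thus correspond to corners of $\Phi(Q)$, and the root edge corresponds to the root corner.

Iterated successors form the *descent path* of an edge of $Q$. One goes to the lower end of the edge, turns around it in a fixed direction up to the first edge going down, and repeats until a local minimum is reached. The path ends at the local minimum lying in the face of $\Phi(Q)$ that contains the initial corner.

## 3. Partition functions of discs

In this section $\omega$ is any real number.

### 3.1. Tutte equations

A *disc* is a labelled map rooted at a corner of an outer face, all other faces being quadrangles. The root corner has label $0$, and the boundary need not be simple. Reading the increments along the boundary gives a word $w$ in the letters $U$ (up) and $D$ (down).

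Let $W(w)$ count discs with word $w$, with weight $t$ per vertex and $\omega$ per alternating inner face. We extend $W$ linearly. It vanishes on unbalanced words, and it is invariant under cyclic shifts and under $U\leftrightarrow D$. We have $W(\emptyset)=t$, and Euler's formula gives $W(w)=O(t^{|w|/2+1})$. Removing the last boundary edge gives

$$W(wU)=W\big(w\,(UUD+DUU+\omega\,UDU)\big)+\sum_{w=w_1Dw_2}W(w_1)W(w_2),\tag{1}$$

and the same equation holds with $U\leftrightarrow D$. These equations, the value of $W(\emptyset)$ and the order bound determine $W$. Indeed, one can argue by induction on the power of $t$ and, for a fixed power, by downward induction on $|w|$.

Set $A=DU$, $B=UD$ and $W_p=W(A^p)=W(B^p)$. Gluing the two boundary edges gives $W_1=t^2+\sum_{n\ge1}Z_nt^{n+2}$.

For a word $w$ in $\mathsf a,\mathsf b,\mathsf c$, let $T(w)$ similarly count edge-coloured triangulated discs, with weight $u$ per vertex. The next lemma uses Penrose's sign rule [Pe]. The corresponding matrix model was solved in [Ko2].

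**Lemma 2.** *Take $\omega=-2$ and $t=-u$. Then $T(\mathsf{aa})=W_1$, and each $T(w)$ is a polynomial in the series $W(w')$.*

*Proof.* Removing an edge gives
$$T(w\mathsf a)=T(w\mathsf{bc})+T(w\mathsf{cb})+\sum_{w=w_1\mathsf aw_2}T(w_1)T(w_2).$$
Let $\chi(w)$ be the value of $w$ in the quaternion group, where $\mathsf a^2=\mathsf b^2=\mathsf c^2=\mathsf{abc}=-1$. Then $T(w)=0$ unless $\chi(w)=\pm1$. Put $\hat T(w)=-\chi(w)T(w)$ and extend it $\mathbb C$-linearly. The functional $\hat T$ is cyclically invariant, and
$$\hat T(w\mathsf a)=\hat T(w[\mathsf b,\mathsf c])+\sum_{w=w_1\mathsf aw_2}\hat T(w_1)\hat T(w_2).$$
The same holds after a cyclic permutation of the three letters. By induction on the number of letters $\mathsf c$, the equation for $\mathsf c$ expresses every $\hat T(w)$ as a polynomial in the values of $\hat T$ on words in $\mathsf a,\mathsf b$.

Put $U=(\mathsf a+\mathrm i\mathsf b)/\sqrt2$ and $D=(\mathsf a-\mathrm i\mathsf b)/\sqrt2$. For a word $w$ in $U,D$ we obtain
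$$\hat T(wU)=\mathrm i\,\hat T(w[\mathsf c,U])+\sum_{w=w_1Dw_2}\hat T(w_1)\hat T(w_2).$$
The single letter $\mathsf c$ may be replaced by $[\mathsf a,\mathsf b]=\mathrm i[U,D]$. Since $-[[U,D],U]=UUD+DUU-2UDU$, this is (1) with $\omega=-2$. The equation for $D$ follows in the same way.

Finally, $\hat T(\emptyset)=-u$, and Euler's formula gives $\hat T(w)=O(u^{|w|/2+1})$. Hence $\hat T=W$ on words in $U,D$. In particular $W_1=\hat T(UD)=T(\mathsf{aa})$. ∎

### 3.2. Reduction to a single series

For $k\ge1$, a *$k$-cap* is a disc with word $B^k$ whose $k$ boundary corners of label $0$ lie at distinct vertices, none of which has a neighbour labelled $-1$. Let $K_k\in t\mathbb R[[t]]$ count $k$-caps, with no weight on these $k$ vertices. Define

$$M(x)=\sum_{k\ge1}K_kx^{k-1}+\sum_{p\ge0}W_px^{-p-1}=\sum_{d\in\mathbb Z}M_dx^d,\qquad N(x)=1-\omega x-M(x),$$

$$m_{i,j}=\frac1{j+1}[x^{-1}]\,x^iM(x)^{j+1}\qquad(i,j\ge0).$$

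We work in $\mathbb R((x))[[t]]$. Note that $m_{i,0}=W_i$.

**Lemma 3.** *If $w$ is balanced and its labels stay nonnegative, then $W(wA)=\sum_{k\ge1}K_kW(wB^{k-1})$.*

*Proof.* Take a disc with word $wA$. Cover its only negative boundary corner with a face $(0,-1,0,1)$, using a new vertex $v$ of label $1$. Consider the component of $v$ in the graph of edges labelled $\{0,1\}$. Let $F$ be the face of this component that contains the new quadrangle.

Suppose that a side of $F$ borders a quadrangle $(0,-1,0,1)$. Then so does the next side. At a vertex labelled $1$, it is the same quadrangle. At a vertex labelled $0$, all edges inside the corner of $F$ lead to label $-1$, and the outer face no longer contains that label.

So $F$ is lined with $k$ such quadrangles, where $2k$ is its degree. It does not contain the outer face, which borders the edges at $v$. Hence it contains a $k$-cap with reversed labels. Erasing the interior of $F$ and the vertex $v$ leaves a disc with word $wB^{k-1}$. Conversely, any such disc and any $k$-cap can be assembled in this way, and the decomposition recovers them. ∎

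Let $H_{i,j}=W(A^iB^j)$. For $i\ge1$, apply (1) to the last letter of $A^i$. The term containing $DUU$ is a cyclic shift of $(UB^jA^{i-1}D)A$, to which Lemma 3 applies. We obtain

$$H_{i,j+1}=H_{i,j}-\omega H_{i+1,j}-\sum_{d\ge-i}M_dH_{i+d,j}\qquad(i\ge1).\tag{2}$$

The next lemma is a form of the characterisation found in [BE2, Proposition 1.4]. We prove it directly for our series.

**Lemma 4.** *The series $M$ satisfies*
$$[x^{-i-1}]\,MN=0\quad(i\ge1),\qquad m_{0,j}=m_{j,0}\quad(j\ge1).\tag{3}$$
*It is the only solution of (3) in $\frac tx\mathbb R[[x,t/x]]$ with $[x^{-1}]M=t$.*

*Proof.* Lemma 3 and label reversal give $H_{i,1}=\sum_kK_kW_{i+k-1}$. So (2) with $j=0$ reads
$$W_i=\omega W_{i+1}+2\sum_kK_kW_{i+k-1}+\sum_{p+p'=i-1}W_pW_{p'}.\tag{4}$$
This is the first equation in (3).

For the second, take a disc with word $B^j$, and join a new vertex of label $-1$ to its $j$ boundary corners of label $0$. In each face $(0,-1,0,1)$, draw the diagonal between the corners of label $0$, oriented with the label $1$ on its left. Keep the connected component of diagonals that surrounds the new vertex.

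Around a vertex of label $0$, diagonals occur exactly where the edges switch between up and down. So each face of the component is *directed*, meaning that it lies on the same side of all its edges. An inner face of degree $k$ contains an arbitrary $k$-cap, with reversed labels if the face lies to the right of its edges. This decomposition is reversible.

Let $V_{i,j}$ count oriented maps with directed inner faces, with weight $t$ per vertex and $K_k$ per inner face of degree $k$. We require the outer face to lie to the left of $i$ consecutive boundary edges and to the right of the remaining $j$. We have just shown that $V_{0,j}=W_j$, and by symmetry $V_{i,0}=W_i=M_{-i-1}$. Removing the first of the $j$ edges gives
$$V_{i,j}=\sum_{d\ge-i}M_dV_{i+d,j-1}.$$
Thus $W_j$ counts walks of $j+1$ steps from $0$ to $-1$, with step weights $M_d$, that stay nonnegative before their last step. A sequence of integers with sum $-1$ has exactly one cyclic shift of this kind. Hence $W_j=m_{0,j}$.

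For uniqueness, say that $[t^n]K_k$ and $[t^{n+p}]W_p$ have *depth* $n$. Suppose that all coefficients of depth less than $n$ are known. Equation (4) determines $[t^{n+i}]W_i$ by induction on $i$. Next consider $[t^{n+j}]m_{0,j}$. All its factors have depth at most $n$. A factor $[t^n]K_k$ occurs only if the other $j$ factors have order $1$ in $t$, and this forces $k\le j$. Moreover, $[t^n]K_j$ occurs with coefficient $1$. So the second equation in (3) determines $[t^n]K_j$ by induction on $j$. ∎

**Proposition 1.** *Every $W(w)$ belongs to the algebra $\mathcal P$ of polynomials in the series $m_{i,j}$.*

*Proof.* We first treat $H_{i,j}$ by a Wiener–Hopf factorisation. Put
$$\mathcal H=1-\sum_{i,j\ge0}H_{i,j}\,x^{-i-1}y^{j+1}.$$
By (2) and $H_{i,0}=W_i$, the series $(1-yN)\,x\mathcal H$ has no negative power of $x$. Write $\log(1-yN)=L_-+L_+$, where $L_-$ collects the negative powers of $x$. Then $e^{L_-}x\mathcal H$ has no negative power either. Since $e^{L_-}\mathcal H-1$ has only negative powers, we get
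$$\mathcal H=\Big(1+\frac{\beta}{x}\Big)e^{-L_-},\qquad\beta=[x^{-1}]L_--\sum_{j\ge0}W_jy^{j+1}.$$
Each coefficient of $L_-$ in $x$ and $y$ is a finite linear combination of the $m_{i,j}$. Hence $H_{i,j}\in\mathcal P$.

For a general word, we use induction on the length. By (1) and cyclic invariance, $W(w_1Rw_2)$ is a polynomial in the values of $W$ on shorter words whenever $R$ is one of
$$UUD+DUU+\omega UDU,\qquad DDU+UDD+\omega DUD.$$
It therefore suffices to show that, modulo these two homogeneous relations, every balanced word is a linear combination of the words $A^iB^j$. The relations define a down-up algebra [BR], in which
$$UA=BU,\quad UB=-(A+\omega B)U,\quad DB=AD,\quad DA=-(B+\omega A)D.$$
In particular $AB=D(UB)=-DAU-\omega DBU=BA$.

A nonempty balanced word is a product of words $Uw'D$ and $Dw'U$ with $w'$ balanced. By induction, $w'$ is a polynomial in $A,B$. Moving the first letter through this polynomial shows that $Uw'D$ and $Dw'U$ are polynomials in $A,B$ too. ∎

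### 3.3. Parametrisation

The following is a Fourier form of the elliptic solution of [Ko1, EZ]. For $|q|<1$, put
$$\psi(z)=\sum_{k\ge1}\frac{z^k}{q^k+q^{-k}+\omega},\qquad\lambda=\frac1{1+2(2+\omega)\psi(1)},$$
$$X(z)=\lambda\big(2\psi(1)-\psi(z)-\psi(1/z)\big),\qquad Y(z)=X(qz).$$
The identity $\psi(qz)+\omega\psi(z)+\psi(z/q)=z/(1-z)$ continues $\psi$ meromorphically to $\mathbb C$. It also gives
$$X(qz)+\omega X(z)+X(z/q)=1.\tag{5}$$
On the annulus $|q|<|z|<1/|q|$, the function $X$ is holomorphic, is invariant under $z\mapsto1/z$, and vanishes to order at least two at $z=1$. The only singularity of $Y$ there is a simple pole at $z=1$.

Integrating over a circle in $1<|z|<1/|q|$, define
$$\Theta(q)=\frac1{2\pi\mathrm i}\oint Y\,dX=\lambda^2\,q\,\partial_q\psi(1),\qquad G_{i,j}(q)=\frac1{2\pi\mathrm i}\oint X^iY^j\,\frac{dz}z.$$
The formula for $\Theta$ follows by multiplying the Laurent series. These functions are meromorphic in $|q|<1$. They have no pole on $[0,1)$ if $\omega\ge0$, and no pole at all if $\omega=-2$. Since $\Theta(q)=q+O(q^2)$, it has an inverse series $q(t)$.

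**Proposition 2.** *We have*
$$m_{i,j}'(t)=G_{i,j}(q(t)),\qquad W_1''(t)=2t\,\frac{q'(t)}{q(t)}.\tag{6}$$

*Proof.* Put $z_1=qz$ and $z_2=1/z$, so that $q=z_1z_2$. Near $(z_1,z_2)=(0,0)$, the ratios $X/z_1$ and $Y/z_2$ are analytic, and both equal $-1$ at the origin. So $(X,Y)$ are local coordinates, and $\Theta/(XY)$ is analytic with value $1$ at the origin. Solving for $Y$ gives $Y=M^\circ(X)$ at $t=\Theta(q)$, where $M^\circ\in\frac tx\mathbb R[[x,t/x]]$ is a convergent series.

For small $q$, the image under $X$ of the circle $|z|=|q|^{-1/2}$ winds once around $0$, inside the domain of convergence of $M^\circ$. Coefficients of $x^{-1}$ can therefore be computed as integrals against $dX$. In particular $[x^{-1}]M^\circ=t$.

We check (3) for $M^\circ$. By (5), the first equation amounts to
$$\oint X^i\,Y(z)\,Y(1/z)\,dX=0\qquad(i\ge1).$$
The form has no pole at $z=1$, so we may integrate over the unit circle. The map $z\mapsto1/z$ preserves the form and reverses that circle, so the integral vanishes. For the second equation, the map $z\mapsto1/(qz)$ exchanges $X$ and $Y$ and reverses the circle $|z|=|q|^{-1/2}$. Hence
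$$\frac1{j+1}\oint Y^{j+1}dX=-\oint XY^j\,dY=\oint X^jY\,dX.$$
Lemma 4 now gives $M^\circ=M$.

Differentiating the integral for $m_{i,j}$ and integrating by parts gives
$$\frac d{dq}m_{i,j}(\Theta(q))=\frac1{2\pi\mathrm i}\oint X^iY^j\,J\,\frac{dz}z,\qquad J=z\,(\partial_zX\,\partial_qY-\partial_qX\,\partial_zY).$$
Note that $dX\wedge dY=J\,\frac{dz}z\wedge dq$. The map $(z,q)\mapsto(qz,q)$ sends $(X,Y)$ to $(Y,1-\omega Y-X)$. It thus preserves both $dX\wedge dY$ and $\frac{dz}z\wedge dq$, so $J(qz)=J(z)$.

Moreover, $J$ is holomorphic on $|q|<|z|<1/|q|$, because $X$ and $\partial_qX$ vanish to order two at $z=1$. So $J$ does not depend on $z$. The case $i=j=0$ gives $J=\Theta'(q)$, which proves the first identity.

Finally, $W_1'=G_{1,0}=2\lambda\psi(1)$, and direct differentiation gives $qG_{1,0}'(q)=2\Theta(q)$. This proves the second identity. ∎

## 4. Existence of the local limits

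We treat the two models together, with the following conventions.

- For quadrangulations, $\omega\ge0$, $\epsilon=1$, $\mathbf M_n=\mathbf Q_n$ and $F_w=W(w)$.
- For triangulations, $\omega=-2$, $\epsilon=-1$, $\mathbf M_n=\mathbf T_n$ and $F_w=T(w)$.

In both cases we use the variable $u=\epsilon t$. By Lemma 2 and Proposition 1, each $F_w$ is a polynomial in the series $m_{i,j}(\epsilon u)$, and
$$Z(u):=W_1(\epsilon u)=u^2+\sum_{n\ge1}Z_nu^{n+2}.$$
Let $\rho$ be the radius of convergence of $Z$.

A *pattern* $e$ is a finite connected rooted planar gluing of decorated quadrangles, or of decorated triangles, along some of their sides. Its boundary components are called *holes*, and we denote their words by $w_1,\dots,w_k$. Let $v(e)$ be the number of vertices not on a hole. Let $\mathrm{wt}(e)=\omega^{\#\text{alternating faces}}$, which is $1$ for triangulations.

We write $e\subset\mathbf M$ if the faces and gluings of $e$ occur in $\mathbf M$ at the root, with distinct faces remaining distinct. For a finite map, this means that $\mathbf M$ is obtained by filling the holes with discs, and these discs are then unique (see [Cu]).

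For $\omega\ge0$, write $\omega=2\cos\theta$, where $\theta\in[0,\pi/2]$ if $\omega\le2$ and $\theta$ is purely imaginary otherwise. Put
$$f(\xi)=\frac{\pi\sinh\theta\xi}{\theta\sinh\pi\xi},\qquad x_*=\frac1{2+\omega},\qquad t_*=\frac{x_*^2\sin\theta}{2\theta},$$
extended by continuity at $\theta=0$ and at $\xi=0$.

**Theorem 1.** *Let $\mathbf M_n$ be either $\mathbf Q_n$, for any fixed $\omega\ge0$, or $\mathbf T_n$.*

1. *The maps $\mathbf M_n$ and their duals converge in law for the local topology. The limit $\mathbf M_\infty$ of $\mathbf M_n$ is a.s. infinite, one-ended and recurrent.*

2. *There are constants $C(w)$ such that, for every pattern $e$,*
$$\mathbb P(e\subset\mathbf M_\infty)=\mathrm{wt}(e)\,\rho^{v(e)}\sum_{i=1}^kC(w_i)\prod_{j\ne i}F_{w_j}(\rho).\tag{7}$$

3. *If $0\le\omega\le2$, then $\rho=t_*$. The probability that the root of $\mathbf Q_\infty$ points to a local maximum of degree $p$, all of whose faces are colourful, is*
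$$\frac{x_*^p}{4\pi}\int_{\mathbb R}\big(1-(1-f(\xi))^p\big)\,d\xi.$$

4. *The uniform Eulerian orientations $\mathbf O_n$ converge in law for the local topology.*

Uniqueness of the fillings gives
$$\mathbb P(e\subset\mathbf M_n)=\mathrm{wt}(e)\,\frac{[u^{n+2}]\,u^{v(e)}\prod_iF_{w_i}}{[u^{n+2}]\,Z}.\tag{8}$$
We shall prove that these ratios converge, and then that the degrees remain finite in the limit.

### 4.1. A property of the function $\Theta$

Let $\omega\ge0$. The Fourier transform of $v\mapsto1/(2\cosh v+\omega)$ is $\frac\theta{\sin\theta}f$. Put
$$q=e^{-2\pi/s},\qquad z=e^{2\pi\mathrm i\xi/s},\qquad\sigma(s)=\sum_{k\in\mathbb Z}f(ks).$$
For $s>0$ and $|\operatorname{Im}\xi|<1$, Poisson summation applied to $x_*+\psi(z)+\psi(1/z)$ gives
$$X=x_*\Big(1-\frac1{\sigma(s)}\sum_{k\in\mathbb Z}f(\xi+ks)\Big),\qquad\lambda=\frac{2\pi x_*\sin\theta}{\theta\,s\,\sigma(s)}.\tag{9}$$
Multiplying $z$ by $q$ amounts to adding $\mathrm i$ to $\xi$. Since $\Theta=-\frac{x_*}2\,q\,\partial_q\lambda$, we obtain
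$$\Theta=t_*\,\frac{\sigma+s\sigma'}{\sigma^2}.\tag{10}$$

**Lemma 5.** *If $0\le\omega\le2$, then $\Theta'>0$ on $[0,1)$. If $\omega>2$, then $\Theta'$ has a zero in $(0,1)$. If $\omega=-2$, then $\Theta'$ has a zero in $(-1,0)$.*

*Proof.* Suppose first that $0\le\omega<2$, and write $\omega=-2\cos2\alpha$ with $0<\alpha<\pi/2$. Let $\vartheta_1,\dots,\vartheta_4$ be the Jacobi theta functions of nome $q^{1/2}$. Let $\wp$ be the corresponding Weierstrass function, with real period $\pi$. Put $g_k=\vartheta_k'/\vartheta_k$ and $g=g_1$, all evaluated at $\alpha$. We use classical identities from [WW, Chapters 20–21].

The product formula for $\vartheta_1$ gives $g=\cot\alpha+4\psi(1)\sin2\alpha=(\cot\alpha)/\lambda$. The heat equation gives $\partial g=g''+2gg'$, where $\partial=-8q\,\partial_q$. Applying it twice, and then using $g''=-\wp'$ and $\wp'''=12\wp\wp'$, we get
$$\begin{aligned}g^3\,\partial^2(1/g)&=2(g'')^2-gg''''-4g^2g'''-4g^3g''\\&=2(\wp')^2+12\wp\wp'g+4\wp''g^2+4\wp'g^3.\end{aligned}$$
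The differences $g_k-g$, for $k=2,3,4$, are the three numbers $\wp'/(2(\wp-e))$, where $e$ runs over the half-period values of $\wp$. Their elementary symmetric functions are $\wp''/\wp'$, $3\wp$ and $\wp'/2$. So the last expression equals $4\wp'g_2g_3g_4$, and
$$q\,\Theta'(q)=-\frac{x_*\cot\alpha}{32}\cdot\frac{\wp'\,g_2\,g_3\,g_4}{g^3}.$$
On $(0,\pi/2)$ we have $\wp'<0$, and the product formulas give $g,g_4>0$ and $g_2,g_3<0$. Hence $\Theta'>0$.

At $\alpha=\pi/2$, the functions $\cot\alpha$, $\wp'$, $g$, $g_3$ and $g_4$ have simple zeros, and $g_2$ has a simple pole. The right-hand side therefore has a nonzero limit. This settles the case $\omega=2$.

If $\omega>2$, write $\theta=\mathrm i\eta$ with $\eta>0$. As $s\to\infty$, (10) gives
$$\Theta/t_*-1=\frac{4\pi}\eta\,s\,e^{-\pi s}\big(\eta\cos\eta s-\pi\sin\eta s+o(1)\big).$$
So $\Theta$ is not monotone.

If $\omega=-2$, then $\Theta'(q)=\sum_{n\ge1}n^2\sigma_1(n)q^{n-1}$, where $\sigma_1(n)$ is the sum of the divisors of $n$. At $q=-1/8$, the first four terms add up to $-5/32$. The others contribute at most $\sum_{n\ge5}\frac35n^48^{1-n}<1/8$. Thus $\Theta'(-1/8)<0<\Theta'(0)$. ∎

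### 4.2. Asymptotic behaviour of the partition functions

A *$\Delta$-domain* is a set $\{|u|<\rho_1,\ u\ne\rho,\ |\arg(u-\rho)|>\phi\}$ with $\rho_1>\rho$ and $0<\phi<\pi/2$. Let $\mathcal A$ be the space of series $F(u)$ that extend analytically to some $\Delta$-domain, in which the limit
$$\delta(F)=\lim_{u\to\rho}F''(u)/Z''(u)$$
exists and is finite.

**Lemma 6.** *We have $0<\rho<\infty$, and every $m_{i,j}(\epsilon u)$ belongs to $\mathcal A$. If $0\le\omega\le2$, then $\rho=t_*$ and, as $u\to\rho$,*
$$Z''(u)\sim\frac{4\pi(\pi-\theta)}{(1-u/\rho)\log^2(1-u/\rho)}.\tag{11}$$
*In the other cases, $Z''(u)\sim\gamma\,(1-u/\rho)^{1/k-1}$ for some $\gamma>0$ and some integer $k\ge2$.*

*Proof.* **Step 1: the radius.** Integrating the second identity in (6) gives
$$r(u):=\epsilon\,q(\epsilon u)=u\exp\Big(\sum_{n\ge1}\frac{(n+1)(n+2)}{2n}Z_nu^n\Big).$$
So $r$ has nonnegative coefficients and radius of convergence $\rho$.

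Let $r_c$ be the first zero of $r\mapsto\Theta'(\epsilon r)$ in $(0,1)$, and let $r_c=1$ if there is none. By Lemma 5, $r_c=1$ exactly when $0\le\omega\le2$. In that case (10) shows that $\Theta\to t_*$ and $\Theta'\to0$ as $q\uparrow1$.

In all cases, $r\mapsto\epsilon\Theta(\epsilon r)$ maps $[0,r_c)$ onto a bounded interval $[0,\rho')$. Its inverse is analytic there, and has unbounded derivative at $\rho'$. Pringsheim's theorem gives $\rho=\rho'$ and $r(\rho)=r_c\le1$. In particular $Z(\rho)<\infty$.

**Step 2: the other points of the circle.** Put $P=Z/u^2$. Every map is obtained in a unique way from a map without multiple edges, by replacing each edge with a disc of perimeter two. This is Tutte's classical core decomposition (see [Tu1]), and it respects decorations and weights. Hence
$$P=1+S(uP^d),$$
where $S$ has nonnegative coefficients, $d=2$ for quadrangulations and $d=3$ for triangulations. Differentiating on $(0,\rho)$ gives $d\,uP^{d-1}S'(uP^d)<1$. So this quantity is at most $1$ at $u=\rho$.

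Let $|u_0|=\rho$ with $u_0\ne\rho$. Since $Z_1>0$, we have $|P(u_0)|<P(\rho)$. So $S$ is analytic at $u_0P(u_0)^d$, and the quantity above has modulus less than $1$ at $u_0$. By the implicit function theorem, $Z$ is analytic at $u_0$. Hence so is $r$, and $|r(u_0)|<r_c$.

By (6), $m_{i,j}'(\epsilon u)$ is meromorphic near each point of $\{|u|\le\rho\}\setminus\{\rho\}$. For $\omega=-2$ it has no poles, since $G_{i,j}$ has none. For $\omega\ge0$ it has nonnegative coefficients and is analytic along $[0,\rho)$. Steps 3 and 4 show that it stays bounded as $u\uparrow\rho$. It is therefore bounded in the disc, and again there are no poles. It remains to work in a neighbourhood of $\rho$ slit along $[\rho,\infty)$.

**Step 3: the case $r_c<1$.** Let $k-1\ge1$ be the order of the zero of $\Theta'$ at $\epsilon r_c$. By local inversion, $r$ is an analytic function of $(1-u/\rho)^{1/k}$ with nonzero linear term. This gives the stated behaviour of $Z''=2ur'/r$. By (6),
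$$m_{i,j}''/W_1''=q\,G_{i,j}'(q)/(2t),\tag{12}$$
which has a finite limit as $u\to\rho$.

**Step 4: the case $r_c=1$.** Put $\kappa=\pi-\theta$. The following estimates hold as $\operatorname{Re}s\to\infty$ with $\operatorname{Im}s$ bounded. By Cauchy's formula they may be differentiated.

From (10), $1-\Theta/\rho=c\,s^\nu e^{-\kappa s}(1+O(1/s))$ with $c>0$, where $\nu=1$ if $\theta>0$ and $\nu=2$ if $\theta=0$. Therefore
$$L:=-\log(1-\Theta/\rho)=\kappa s-\nu\log s-\log c+O(1/s),\qquad dL/ds\to\kappa.$$
For large $s_0$, the function $L$ is thus injective on the half-strip $\{\operatorname{Re}s>s_0,\ |\operatorname{Im}s|<4\}$. Since $4\kappa>\pi$, Rouché's theorem shows that its image contains all points with large real part and imaginary part in $[-\pi,\pi]$. So $s$ extends analytically, as a function of $u$, to a slit neighbourhood of $\rho$. There we have
$$s\sim L/\kappa,\qquad\frac{ds}{du}\sim\frac1{\kappa(\rho-u)}.$$
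Since $Z''=4\pi u\,s^{-2}\,ds/du$, this proves (11).

Next, $G_{i,j}=\frac1s\int_{-s/2}^{s/2}X^iY^j\,d\xi$, where $X$ and $Y$ are given by (9) at $\xi-\mathrm i/2$ and $\xi+\mathrm i/2$. This identity extends to complex $s$ by analytic continuation, with the integral taken along the segment. Indeed, the poles of $f$ lie in $\mathrm i\mathbb Z\setminus\{0\}$ and are avoided when $\operatorname{Re}s$ is large.

On the segment, $\sigma-1$ and the sum of the terms $k\ne0$ in (9) are $O(e^{-c'\operatorname{Re}s})$ for some $c'>0$. Moving the path to the real axis gives
$$G_{i,j}=x_*^{i+j}\big(1-I_{i,j}/s\big)+O(e^{-c'\operatorname{Re}s}),$$
$$I_{i,j}=\int_{\mathbb R}\Big(1-\big(1-f(\xi-\tfrac{\mathrm i}2)\big)^i\big(1-f(\xi+\tfrac{\mathrm i}2)\big)^j\Big)d\xi.$$
As $q\,\partial_q=\frac{s^2}{2\pi}\partial_s$, the ratio (12) converges, and
$$\delta(m_{i,j})=\frac{x_*^{i+j}I_{i,j}}{4\pi\rho}.\tag{13}$$
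This completes the proof. ∎

**Proposition 3.** *The space $\mathcal A$ is an algebra containing $u$ and every $F_w$. We have $\delta(u)=0$ and, for $F,G\in\mathcal A$,*
$$\delta(FG)=\delta(F)G(\rho)+F(\rho)\delta(G),\qquad\frac{[u^n]F}{[u^n]Z}\xrightarrow[n\to\infty]{}\delta(F).$$
*In particular $Z_{n+k}/Z_n\to\rho^{-k}$ for each $k$.*

*Proof.* By Lemma 6, $Z''$ tends to infinity at $\rho$ and is integrable along segments ending at $\rho$, uniformly in their direction. So for $F\in\mathcal A$, the derivative $F'$ is bounded near $\rho$, and $F$ has a limit $F(\rho)$.

Dividing $(FG)''=F''G+2F'G'+FG''$ by $Z''$ gives the product rule. Thus $\mathcal A$ is an algebra, and it contains each $F_w$ by Lemma 6. The limit of the coefficient ratios follows from the transfer theorems [FS, Theorems VI.1–VI.4], applied to $Z''$ and to $F''-\delta(F)Z''$. For the last assertion, take $F=u^kZ$. ∎

*Remark.* For $0\le\omega\le2$, (11) gives $Z_n\sim4\pi(\pi-\theta)\rho^{-n}/(n\log n)^2$. At $\omega=0$ and $\omega=1$ this agrees with [BE1], including the constants.

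### 4.3. Degrees and descent paths

The first estimate extends a cutting argument of [AMS] to an arbitrary number of edges.

**Lemma 7.** *For every integer $\ell\ge1$, the degree of the root vertex of $\mathbf M_n$ satisfies*
$$\limsup_{n\to\infty}\mathbb P(\deg\ge3\ell)\le\frac6\rho\,(1+\rho/2)^{1-\ell}.$$

*Proof.* Let $d$ be the number of darts leaving the root vertex that have the same type as the root. Choose $k$ of them, including the root. Double each chosen edge, and split the root vertex at the $k$ digons so created. The other endpoints are not split. The digons merge into one face, with word $B^k$ or $\mathsf a^{2k}$.

In the first case, fill this face with a vertex of label $-1$ joined to the $k$ corners of label $0$. In the second, fill it with a vertex of a fixed third colour joined to all $2k$ corners. Keep a specified copy of the root edge as the root.

For fixed $k$, this is a weight-preserving injection into the maps of size $n+k$. Hence
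$$\mathbb E\binom{d-1}{k-1}\le\frac{Z_{n+k}}{Z_n}.$$
By Proposition 3, $p=\limsup_n\mathbb P(d\ge\ell)$ satisfies $p\binom{\ell-1}{k-1}\le\rho^{-k}$ for every $k$. Multiplying by $(\rho/2)^{k-1}$ and summing over $k$ gives $p\,(1+\rho/2)^{\ell-1}\le2/\rho$.

By the symmetries of the decorations, $d$ has the same law at a uniform dart as at the root. At any vertex, at least a third of the darts have the most frequent type. Therefore $\mathbb P(\deg\ge3\ell)\le3\,\mathbb P(d\ge\ell)$. ∎

The passage from $\mathbf Q_n$ to $\mathbf O_n$ is not continuous for the local topology, because a descent path may reach small labels far from the root. A similar obstacle for Schaeffer's bijection is overcome in [Me] by an estimate that is uniform in the size. The next lemma plays that role here.

**Lemma 8.** *Let $\omega=0$, and let $\Lambda$ be the number of edges on the descent path of the root edge of $\mathbf Q_n$. Then $\mathbb E[\Lambda-1]\le Z_{n+2}/Z_n$.*

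*Proof.* Let $e_1,\dots,e_\Lambda$ be the path, and choose $i<\Lambda$. Let $v$ be the lower end of $e_i$, and let $h$ be its label. As we turn around $v$ from $e_i$ to $e_{i+1}$, the last corner swept lies in a face $(h+1,h,h-1,h)$. All earlier swept corners lie between two upward edges.

Join the two corners of label $h$ in this face by two paths of length two. The first one in the turning order passes through a new vertex $v_-$ of label $h-1$. The second passes through a new vertex $v_+$ of label $h+1$. The face is replaced by three colourful faces.

The new descent path follows $e_1,\dots,e_i$ and then stops at $v_-$. This identifies $i$ and $v_-$, and $v_+$ is the next neighbour of $v$. So the construction is an injection into the colourful quadrangulations with $n+2$ faces. ∎

### 4.4. Proof of the main result

**Convergence.** Set $C(w)=\delta(F_w)$. By Proposition 3, the probability (8) converges to the right-hand side of (7).

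Let $E_r(\mathbf M)$ be the pattern formed by the faces at dual distance at most $r$ from the root face, glued along the sides of the faces at distance less than $r$. It has finitely many possible values. For each such value $e$, the events $\{E_r=e\}$ and $\{e\subset\mathbf M\}$ coincide. The patterns $E_r$ determine the dart balls.

Hence $\mathbf M_n$ converges in law for the dart topology, and its limit satisfies (7). Patterns without holes have probability zero, so the limit is infinite. By Lemmas 1 and 7, the convergence holds for the local topology. The duals have bounded degree, so they also converge locally.

**One end.** Fix a pattern $e$ and one of its holes $i$. Fill all other holes with finite discs, and apply (7) to the resulting pattern, which has a single hole. Summing over the fillings gives exactly the $i$-th term of (7).

For an infinite map, these events are disjoint as $i$ and the fillings vary. They therefore exhaust $\{e\subset\mathbf M_\infty\}$ up to a null set. So a.s., for every $r$, all holes of $E_r(\mathbf M_\infty)$ but one have finite fillings.

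Since degrees are finite, any given finite set of vertices lies in the interior of $E_r$ for large $r$. The filling of the remaining hole is connected, avoids that set, and contains all but finitely many vertices. Thus $\mathbf M_\infty$ is one-ended.

**Recurrence.** Gurel-Gurevich and Nachmias [GN, Theorem 1.1] proved that a local limit of finite planar graphs, rooted proportionally to the degree, is a.s. recurrent if its root degree has an exponential tail. This applies by Lemma 7. Assertions 1 and 2 are proved.

**Assertion 3.** Removing a local maximum of degree $p$ whose faces are all colourful leaves an arbitrary disc with word $A^p$. The limiting probability is therefore $\delta(uW_p)=\rho\,\delta(m_{p,0})$. The formula follows from (13), after shifting the contour in $I_{p,0}$ by $\mathrm i/2$.

**Assertion 4.** Take $\omega=0$. Each dart ball of $\Phi(Q)$ is determined by a ball of $Q$ of fixed radius. By assertion 1, $\Phi(\mathbf Q_n)$ converges in law for the dart topology, and hence so does its dual $\mathbf O_n$. By Lemma 1, it remains to show that the degree of the root face of $\Phi(\mathbf Q_n)$ is tight.

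Fix $\eta>0$, and let $v$ be the end of the descent path of the root edge. By Lemma 8 and Proposition 3, the length of this path is tight. Since $\mathbf Q_n$ converges locally, there is an $R$ such that, for every $n$, with probability at least $1-\eta$ all darts leaving $v$ are within $R$ moves of the root.

At most $2n/k$ local minima correspond to faces of $\Phi(\mathbf Q_n)$ of degree at least $k$, and this set does not depend on the root. Choose one dart at each of them, independently of the root. At most $4^R\cdot2n/k$ darts lie within $R$ moves of a chosen dart. The root is uniform among the $2n$ upward darts, so
$$\mathbb P\big(\text{the root face of }\Phi(\mathbf Q_n)\text{ has degree at least }k\big)\le\eta+4^R/k.$$
This gives the required tightness, and Theorem 1 follows. ∎
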